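\documentclass[11pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\title[The affine Plateau problem in all dimensions]{Classical solutions of the affine Plateau problem in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{abstract}
We prove that the first boundary value problem for the affine maximal surface equation, in which both the function and its gradient are prescribed on the boundary, has a unique classical solution in every dimension for uniformly convex data. The affine mean curvature may be any prescribed bounded function. We also prove that solutions of the affine Plateau problem for a portion of a uniformly convex closed hypersurface are smooth in the interior and have the prescribed tangent planes along the boundary. Interior regularity was established by Trudinger and Wang in dimension two. The attainment of the boundary condition is new in that dimension as well.
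\end{abstract}

\maketitle

\section{Introduction}

We study boundary value problems for the prescribed affine mean curvature equation
\begin{equation}\label{amc}
\A[u]:=\sum_{i,j=1}^n U^{ij}w_{ij}=f,\qquad w=(\det D^2u)^{\theta-1},\qquad \theta=\frac1{n+2}.
\end{equation}
Here $u$ is a convex function of $n\geq2$ variables and $(U^{ij})$ is the cofactor matrix of $D^2u$. When $f=0$, this is the affine maximal surface equation, the Euler--Lagrange equation of the affine area $\int(\det D^2u)^\theta dx$. It couples a Monge-Amp\`ere equation for $u$ with a linearized Monge-Amp\`ere equation for $w$. It has been a principal motivation for the theory of the latter, which includes the interior Harnack inequality of Caffarelli and Guti\'errez \cite{CG}, the boundary estimates of Le and Savin \cite{LS}, and the boundary Harnack inequality of Le \cite{L17}.

Two problems going back to Chern \cite{Ch} and Calabi \cite{Cal} have guided the study of \eqref{amc}. The first is the affine Bernstein problem. Trudinger and Wang \cite{TW00} solved it for $n=2$, and found the singular affine maximal graph $\sqrt{|x'|^9+x_{10}^2}$ for $n=10$. Two recent preprints \cite{O1,O2} give a positive answer for $3\leq n\leq9$ and a smooth counterexample for $n=10$.

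The second is the affine Plateau problem. It asks for an affine maximal hypersurface with a given boundary and given tangent planes along that boundary. For graphs, it is the first boundary value problem
\begin{equation}\label{fbvp}
\A[u]=f\ \text{ in }\Omega,\qquad u=\varphi,\quad Du=D\varphi\ \text{ on }\p\Omega .
\end{equation}
Trudinger and Wang \cite{TW05} relaxed the condition on the tangent planes to an inclusion of Gauss images, and proved that the relaxed variational problem has a maximizer in every dimension. They showed that the maximizer is smooth in the interior when $n=2$, and reduced its smoothness in higher dimensions to strict convexity. Zhou \cite{Z} carried out a parallel program for Abreu's equation. Two questions were left open by \cite{TW05}; see also \cite{W}.
\begin{itemize}
\item[(Q1)] Is the maximizer smooth when $n\geq3$?
\item[(Q2)] Does it satisfy $Du=D\varphi$ on $\p\Omega$, or can it have a corner there?
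\end{itemize}
To our knowledge, (Q2) has remained open even for $n=2$. In contrast, the second boundary value problem, where $u$ and $w$ are prescribed on $\p\Omega$, is well understood \cite{TW08,CW,L16}. Its data give boundary bounds for $\det D^2u$, and such bounds are what the linear theory in \cite{LS,L17} requires. The data in \eqref{fbvp} do not prescribe the determinant anywhere.

We answer both questions affirmatively in all dimensions, for graphs and for portions of closed convex hypersurfaces. Thus the Plateau problem, unlike the Bernstein problem, has no critical dimension.

Section \ref{main-sec} contains the statements. Known facts are collected in Section \ref{prelim-sec}. In Section \ref{approx-sec}, we approximate maximizers by smooth functions. Section \ref{det-sec} proves two estimates for the Hessian determinant and draws their consequences for sections. Problem \eqref{fbvp} is solved in Section \ref{graph-sec}, and the parametric problem in Section \ref{plateau-sec}.

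\section{Statement of the main results}\label{main-sec}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded domain such that
\begin{equation}\label{ext-ball}
\text{each point of $\p\Omega$ lies on the boundary of a ball disjoint from $\Omega$.}
\end{equation}
This holds if $\p\Omega\in C^{1,1}$, and also if $\Omega$ is convex. On the boundary data we assume that
\begin{equation}\label{data}
\varphi:\R^n\to\R\text{ is convex, and }\varphi\in C^{2,1},\ D^2\varphi>0\text{ in a neighborhood of }\overline\Omega .
\end{equation}
For a convex function $v$, let $\p^2v$ be its Aleksandrov Hessian, which exists almost everywhere. Following \cite{TW05}, we maximize
$$\J(v)=\int_\Omega\Big\{\frac1\theta(\det\p^2v)^\theta-fv\Big\}\,dx$$
over the class $S[\varphi,\Omega]$ of convex functions on $\R^n$ that equal $\varphi$ outside $\Omega$. Members of this class may have corners along $\p\Omega$.

\begin{theorem}[Classical solvability of the first boundary value problem]\label{graph-thm}
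Assume \eqref{ext-ball}--\eqref{data}, and let $f\in L^\infty(\Omega)$. Then $\J$ has exactly one maximizer $u$ in $S[\varphi,\Omega]$. It satisfies
$$u\in C^1(\overline\Omega)\cap W^{4,q}_{loc}(\Omega)\ \text{ for all }n<q<\infty,\qquad D^2u>0\ \text{ in }\Omega,$$
and it solves \eqref{fbvp}. No other function with these properties solves \eqref{fbvp}. If $f$ is smooth in $\Omega$, then so is $u$.
\end{theorem}

We turn to hypersurfaces that need not be graphs. The affine area of a convex body $K\subset\R^{n+1}$ is $A(K)=\int_{\p K}\kappa^\theta d\mathcal H^n$, where $\kappa$ is the generalized Gauss curvature. Let $K_0$ be a convex body whose boundary is $C^{2,1}$ and has positive curvature. Let $\M_0\subset\p K_0$ be a relatively open set with nonempty $C^{1,1}$ boundary $\Gamma$, and put $\N=\p K_0\setminus\M_0$. We keep $\N$ fixed and replace $\M_0$.

\begin{theorem}[Affine Plateau problem]\label{plateau-thm}
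Suppose that the Gauss image of $\M_0$ contains no open hemisphere. Then $A$ attains its maximum among convex bodies $K$ with $\N\subset\p K$. For every maximizer $K$:
\begin{itemize}
\item[(i)] $\M=\p K\setminus\N$ is a smooth affine maximal hypersurface with positive curvature;
\item[(ii)] $\p K$ is $C^1$, so that $\M$ and $\M_0$ have the same tangent planes along $\Gamma$.
\end{itemize}
\end{theorem}

The hemisphere condition is the one found in \cite{TW05} for the existence of a maximizer.

\begin{remark}
We obtain $C^1$ regularity at the boundary, and do not claim higher regularity there. The formulation in \cite{TW05} also allows immersed, locally convex $\M_0$. We treat only graphs of convex functions and portions of closed convex hypersurfaces.
\end{remark}

The answer to (Q2) comes from the following estimate. Its second part is a Hopf type bound, in which $w$ is controlled by the height above a plane.

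\begin{theorem}[Lower bound for the determinant]\label{hopf-thm}
Let $u\in C^4(B_R)$ with $D^2u>0$. Let $y\in B_R$ and $s\in\R$ satisfy $0<u(y)-s\leq\Lambda$, and set
$$\eta(x)=u(x)+Du(x)\cdot(y-x)-s.$$
Assume that $V=\{\eta>0\}\subset\subset B_R$ and that $\A[u]\geq-\Lambda$ in $V$. Then, with $C=C(n,R,\Lambda)$:
\begin{itemize}
\item[(i)] $w\eta^{n+1}\leq C$ in $V$;
\item[(ii)] if $\ell$ is affine, $\ell<u$ in $\overline V$ and $\ell(y)<s$, then
$$w\eta^{n+1}\leq C\,\frac{u-\ell}{s-\ell(y)}\quad\text{in }V.$$
\end{itemize}
\end{theorem}

Geometrically, $V$ is the part of the graph that is visible from the point $(y,s)$. At a corner on $\p\Omega$, part (ii) forces $\det D^2u$ to be at least of order $t^{-(n+2)/(n+1)}$ at height $t$ above the tangent plane of $\varphi$. Convexity allows only the order $t^{-1}$ on average, so there is no corner.

Once corners are excluded, a flat piece of the graph that reaches the boundary must be a segment, and the graph must leave it quadratically. At the interior endpoint of such a segment, a scale invariant upper bound for the determinant shows that the sublevel sets are too large for quadratic growth. Hence all flat pieces are compactly contained in $\Omega$, and Caffarelli's localization theorem removes them. This answers (Q1).

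Several of our tools have predecessors. Determinant estimates of Pogorelov type for \eqref{amc} and for its Legendre transform, including a version of Theorem \ref{hopf-thm}(i), are due to Trudinger and Wang \cite{TW00,TW05}. So is the idea of approximating maximizers by penalized second boundary value problems. We add a penalty on the Legendre transform, which is what makes Theorem \ref{hopf-thm} available at boundary points. The test function in Proposition \ref{upper} adapts a device of Tso \cite{Ts} from the Gauss curvature flow. Tilting sections at an extreme point is Caffarelli's idea \cite{C1}, and Mooney \cite{Mo} used volumes of sections to study singular solutions of the Monge-Amp\`ere equation.

The letters $c,C$ stand for positive constants that may change from line to line.

\section{Affine area and the Monge-Amp\`ere equation}\label{prelim-sec}

For a convex function $v$, we write $\p v$ for its subdifferential, $v^*$ for its Legendre transform, $\mu_v$ for its Monge-Amp\`ere measure, and
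$$A(v,E)=\int_E(\det\p^2v)^\theta dx.$$
H\"older's inequality gives $A(v,E)\leq\mu_v(E)^\theta|E|^{1-\theta}$. Two convex functions that agree on a measurable set have the same Aleksandrov Hessian almost everywhere on it. We use freely John's lemma, Aleksandrov's maximum principle and the weak continuity of $\mu_v$; see \cite{L24}.

Since $n\theta<1$, the function $H\mapsto(\det H)^\theta$ is concave on nonnegative matrices and strictly concave on positive definite ones. The singular part of the distributional Hessian of a convex function is nonnegative. Therefore, if $v\in C^2$, $D^2v>0$, and $u$ is convex, then
\begin{equation}\label{concave}
\frac1\theta\big(A(u,E)-A(v,E)\big)\leq\int_E wV^{ij}\,d(u-v)_{ij},
\end{equation}
where $w$ and $(V^{ij})$ are formed from $v$, and repeated indices are summed.

We call a convex function on $\R^n$ \emph{standard} if it equals $|x|^2/2$ plus a constant outside some ball. The Legendre transform of a standard function is standard. A convex function defined near a closed ball agrees on that ball with a standard function. Indeed, take the maximum of $|x|^2/2-C$, with $C$ large, and of its supporting planes at points of the ball.

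\begin{lemma}[\cite{Lu,H,TW05}]\label{area-lem}
{\rm (i)} If convex functions $v_k$ converge uniformly to $v$ near a compact set $E$, then $\limsup A(v_k,E)\leq A(v,E)$. The functional $A(K)$ is upper semicontinuous in the Hausdorff metric.

{\rm (ii)} If $v$ is standard and $R$ is large, then $A(v,B_R)=\int_{B_R}(\det\p^2v^*)^{1-\theta}dp$.

{\rm (iii)} For a convex body $K$ with support function $h_K$, we have $A(K)=\int_{S^n}F_K^{1-\theta}d\sigma$. Here $F_K$ is the determinant of the Aleksandrov Hessian of $h_K$ restricted to the tangent space of the sphere. In the coordinates $(p,-1)$ on the lower hemisphere, $F_K^{1-\theta}d\sigma=(\det\p^2h)^{1-\theta}dp$, where $h(p)=h_K(p,-1)$.
\end{lemma}

\begin{theorem}[Localization theorem \cite{C1}]\label{loc-thm}
Let $u$ be convex in a ball $B$, with $c\,dx\leq\mu_u\leq C\,dx$. If the contact set of $u$ with a supporting plane has more than one point, then it has no extreme point in $B$.
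\end{theorem}

\begin{theorem}[\cite{CG,C2,TW05}]\label{int-thm}
Let $v\in C^4(\overline S)$ be convex and equal to an affine function $\ell$ on $\p S$, where $S$ is convex and $B_r(x_0)\subset S\subset B_{1/r}(x_0)$. If $\Lambda^{-1}\leq\det D^2v\leq\Lambda$ and $|\A[v]|\leq\Lambda$ in $S$, then
$$\|v-\ell\|_{W^{4,q}(B_{r/2}(x_0))}\leq C(n,q,r,\Lambda)\quad\text{for all }q<\infty .$$
\end{theorem}

This follows by applying, in turn, the Caffarelli--Guti\'errez H\"older estimate to $w$ (see \cite{L24} for bounded right hand sides), Caffarelli's $C^{2,\alpha}$ estimate to $v$, and the linear $W^{2,q}$ theory.

The last result is a special case of the solvability of the second boundary value problem. It is here that the boundary theory of the linearized Monge-Amp\`ere equation enters our proof.

\begin{theorem}[\cite{CW,L16}]\label{sbvp}
Let $g\in L^\infty(B_R)$, $c_0\in\R$ and $n<q<\infty$. The problem
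$$\A[v]=g\ \text{ in }B_R,\qquad v=c_0,\quad w=1\ \text{ on }\p B_R$$
has a unique uniformly convex solution $v\in W^{4,q}(B_R)$. Moreover, $\|v\|_{W^{4,q}(B_R)}\leq C$ and $\det D^2v\geq C^{-1}$, where $C$ depends only on $n,q,R,c_0$ and an upper bound for $\|g\|_{L^\infty}$.
\end{theorem}

\section{Approximation of maximizers}\label{approx-sec}

Fix $f\in L^\infty(\R^n)$. Let $u$ be standard, and let $G,G^*\subset\R^n$ be bounded open sets, possibly empty. A convex function $v$ on $\R^n$ is a \emph{competitor} for $u$ in $(G,G^*)$ if
\begin{equation}\label{compet}
v\leq u\ \text{ outside }G,\qquad v^*\leq u^*\ \text{ outside }G^*.
\end{equation}
From $x\cdot p\leq v(x)+v^*(p)$, we see that for every competitor $v$,
\begin{equation}\label{pin}
x\notin G,\quad p\in\p u(x)\setminus G^*\quad\Longrightarrow\quad v(x)=u(x),\quad v^*(p)=u^*(p).
\end{equation}
In particular, $v=u$ outside a large ball $B$. We say that $u$ is \emph{maximal in $(G,G^*)$} if every competitor satisfies
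$$\frac1\theta A(v,B)-\int_Bfv\leq\frac1\theta A(u,B)-\int_Bfu .$$

The two constraints in \eqref{compet} act in opposite directions. This is reflected in the two one-sided inequalities of the next proposition.

\begin{propo}\label{approx}
Let $u$ be maximal in $(G,G^*)$. Choose $R$ so that $G\cup G^*\subset B_{R-2}$ and $u-|x|^2/2$ is constant outside $B_{R-2}$, and put $B=B_R$. Then there are uniformly convex functions $u_k\in C^3(\overline B)\cap C^4(B)$ and functions $\tilde f_k$ such that
$$u_k\to u\ \text{uniformly in }\overline B,\qquad \liminf_{k\to\infty}\min_{\p B}|Du_k|\geq R,$$
$|\tilde f_k|\leq\|f\|_{L^\infty}+1$, $\tilde f_k\to f$ in $L^1(B)$, and
\begin{align}
\A[u_k](x)&\leq\tilde f_k(x)\quad\text{if }\dist(x,\R^n\setminus G)\geq1/k,\label{super}\\
\A[u_k](x)&\geq\tilde f_k(x)\quad\text{if }\dist(Du_k(x),\R^n\setminus G^*)\geq1/k.\label{sub}
\end{align}
\end{propo}

\begin{proof}
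Let $f_k$ be mollifications of $f$ converging to $f$ in $L^1(B)$, and define
$$a_k(x)=k^{n+1}\big(1-k\dist(x,\R^n\setminus G)\big)^+,\qquad b_k(p)=k^{n+1}\big(1-k\dist(p,\R^n\setminus G^*)\big)^+ .$$
Let $P_0(t)=\sqrt{1+t^2}-1$ and $P(t)=P_0(t^+)$. These functions are convex and nonnegative, they vanish at $0$, and their derivatives are Lipschitz and bounded by $1$. Hence $tP_0'\geq P_0$ and $tP'\geq P$. For $v\in C^2(\overline B)$, put
$$\delta_v=x\cdot Dv-v-u^*(Dv),$$
and note that $\delta_v\leq u-v$. Finally, for $M>0$, let $\chi(t)=\min(t^+,M)$.

\smallskip
\emph{Step 1: the penalized problem.} Consider
\begin{equation}\label{pen}
\A[v]=f_k+P_0'(v-u)+a_kP'(v-u)-b_k(Dv)P'(\delta_v)\chi(\det D^2v)\quad\text{in }B,
\end{equation}
with $v=u$ and $w=1$ on $\p B$. The right hand side is a continuous map from $C^2(\overline B)$ into a bounded subset of $C(\overline B)$. Composing it with the solution operator of Theorem \ref{sbvp}, we get a map of $C^2(\overline B)$ into itself with relatively compact range. This map is continuous by the uniqueness in that theorem. Schauder's fixed point theorem gives a uniformly convex solution $v\in W^{4,q}(B)\subset C^3(\overline B)$. The right hand side of \eqref{pen} is then Lipschitz, so $v\in C^4(B)$.

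\smallskip
\emph{Step 2: an energy inequality.} Since $v$ is constant on $\p B$, we have $V^{ij}\nu_i\nu_j=(v_\nu/R)^{n-1}$ and $D(u-v)=(R-v_\nu)\nu$ there, where $\nu$ is the outer normal. The matrix $(V^{ij})$ is divergence free. Integrating by parts twice in \eqref{concave} gives
$$\frac1\theta\big(A(u,B)-A(v,B)\big)\leq\int_B(u-v)\A[v]-I(v),\qquad I(v)=\int_{\p B}(v_\nu/R)^{n-1}(v_\nu-R).$$
Insert \eqref{pen}, and use $\delta_v\leq u-v$ and $P'\geq0$. We obtain
\begin{equation}\label{energy}
\begin{split}
\frac1\theta A(u,B)-\int_Bf_ku&+\int_B\Big\{P_0(v-u)+a_kP(v-u)+b_k(Dv)P(\delta_v)\chi(\det D^2v)\Big\}+I(v)\\
&\leq\frac1\theta A(v,B)-\int_Bf_kv .
\end{split}
\end{equation}
Let $m=\mu_v(B)$. By the divergence theorem, $nm=\int_{\p B}(v_\nu/R)^{n-1}v_\nu$, and so $I(v)\geq nm-Cm^{1-1/n}$. Aleksandrov's maximum principle gives $\|v\|_{L^\infty}\leq C(1+m^{1/n})$. Also $A(v,B)\leq Cm^\theta$. As $n\geq2$, \eqref{energy} yields
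\begin{equation}\label{mass}
\mu_v(B)+\|v\|_{L^\infty(B)}\leq C,
\end{equation}
with $C$ independent of $k$ and $M$.

\smallskip
\emph{Step 3: removing the truncation.} We have $\A[v]\leq C_k$, with $C_k$ independent of $M$. At an interior minimum of $\log w-v$,
$$0\leq\frac{v^{ij}w_{ij}}w-n\leq C_k(\det D^2v)^{-\theta}-n,$$
where $(v^{ij})=(D^2v)^{-1}$. So $w$ is bounded below at that point. With \eqref{mass} and $w=1$ on $\p B$, this bounds $\det D^2v$ from above in $B$, independently of $M$. We take $M$ larger than this bound and call the resulting solution $u_k$. Set $\tilde f_k=f_k+P_0'(u_k-u)$. Then \eqref{super} and \eqref{sub} follow from \eqref{pen}.

\smallskip
\emph{Step 4: the limit.} By \eqref{mass} and Aleksandrov's maximum principle, a subsequence of $u_k$ converges uniformly in $\overline B$ to a convex function $v$, with $v=u$ on $\p B$. We relabel it; \eqref{super} and \eqref{sub} remain valid. Let $u_k^*$ and $v^*$ be the Legendre transforms taken over $\overline B$. Then $u_k^*\to v^*$ uniformly. By \eqref{energy}, \eqref{mass} and the change of variables $p=Du_k(x)$,
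\begin{equation}\label{penalties}
\int_Ba_kP(u_k-u)\,dx+\int_{Du_k(B)}b_kP(u_k^*-u^*)\,dp\leq C.
\end{equation}
If $x\notin G$, the integral of $a_k$ over $B_{1/k}(x)$ is at least $ck$. Hence $v\leq u$ in $B\setminus G$.

In particular, $v\leq u$ near $\p B$, with equality on $\p B$. So, for $|p|<R$, the maximum of $p\cdot x-v(x)$ is not attained on $\p B$. It follows that $Du_k(B)$ contains any given compact subset of $B$ when $k$ is large. The second term in \eqref{penalties} now gives $v^*\leq u^*$ in $B\setminus G^*$. As in \eqref{pin}, with $p=x$, we find $v=u$ in $B\setminus B_{R-2}$. Thus $v$, extended by $u$, is a competitor.

By convexity and the uniform convergence near $\p B$, we have $\liminf\min_{\p B}\p_\nu u_k\geq R$. Hence $\liminf I(u_k)\geq0$. By Lemma \ref{area-lem}(i) on compact subsets of $B$, and by \eqref{mass} near $\p B$, we have $\limsup A(u_k,B)\leq A(v,B)$. Passing to the limit in \eqref{energy}, we get
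$$\frac1\theta A(u,B)-\int_Bfu+\int_BP_0(v-u)\leq\frac1\theta A(v,B)-\int_Bfv .$$
Since $u$ is maximal, $v=u$. Consequently $\tilde f_k\to f$ in $L^1(B)$.
\end{proof}

\section{Determinant estimates and the geometry of sections}\label{det-sec}

\subsection{Estimates for smooth functions}
Let $u\in C^4$ with $D^2u>0$. We write
$$d=\det D^2u,\qquad L=u^{ij}\p_{ij},\qquad\langle g,h\rangle=u^{ij}g_ih_j,\qquad\|g\|^2=\langle g,g\rangle .$$
Then
\begin{equation}\label{logw}
L\log w=\A[u]d^{-\theta}-\|\log w\|^2,\qquad\log d=-\frac{n+2}{n+1}\log w .
\end{equation}
If $\Phi=\Phi(p)$ is evaluated at $p=Du(x)$, the chain rule and $u^{ij}u_{ijk}=(\log d)_k$ give
\begin{equation}\label{chain}
L\Phi=\tr(D_p^2\Phi\,D^2u)+\langle\Phi,\log d\rangle,\qquad\langle\Phi,g\rangle=D_p\Phi\cdot Dg .
\end{equation}
For $\Phi=u^*$, we have $D_p\Phi=x$, and the trace equals $n$.

\begin{proof}[Proof of Theorem \ref{hopf-thm}]
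In terms of $p=Du(x)$, we have $\eta=p\cdot y-u^*(p)-s$. Also $\eta\leq u(y)-s\leq\Lambda$. Put $\omega=\log w$ and $\lambda=\log\eta$. By \eqref{logw} and \eqref{chain},
$$L\lambda=-\frac n\eta-\frac{n+2}{n+1}\langle\lambda,\omega\rangle-\|\lambda\|^2 .$$
Let $g\in C^2(\overline V)$ be positive, and put $\gamma=\log g$. The function $z=\omega+(n+1)\lambda-\gamma$ attains its maximum in $V$. At a maximum point, $D\omega=D\gamma-(n+1)D\lambda$, and therefore
\begin{align*}
L\omega&=\A[u]d^{-\theta}-\|\gamma\|^2+2(n+1)\langle\gamma,\lambda\rangle-(n+1)^2\|\lambda\|^2,\\
(n+1)L\lambda&=-\frac{n(n+1)}\eta-(n+2)\langle\gamma,\lambda\rangle+(n+1)^2\|\lambda\|^2,\\
-L\gamma&=-\frac{Lg}g+\|\gamma\|^2 .
\end{align*}
We add these identities and use $\langle\gamma,\lambda\rangle=(y-x)\cdot Dg/(g\eta)$. This gives
\begin{equation}\label{key}
0\geq Lz\geq-\Lambda d^{-\theta}+\frac n\eta\Big(\frac{(y-x)\cdot Dg}g-(n+1)\Big)-\frac{Lg}g .
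\end{equation}

(i) Take $g=2R^2-|x|^2$. Then $-Lg/g\geq nR^{-2}d^{-1/n}$, and \eqref{key} gives $d^{-1/n}\leq C(d^{-\theta}+\eta^{-1})$. Since $\theta<1/n$ and $\eta\leq\Lambda$, we get $d^{-1/n}\leq C/\eta$. Hence $w\leq C\eta^{-n(1-\theta)}$ at the maximum point. As $n(1-\theta)<n+1$, it follows that $z\leq C$.

(ii) Take $g=u-\ell$, and let $m=s-\ell(y)>0$. Then $Lg=n$ and $(y-x)\cdot Dg=\eta+m-g$. So \eqref{key} becomes
$$0\geq-\Lambda d^{-\theta}+\frac n\eta\Big(\frac mg-(n+2)\Big).$$
By (i), $\eta d^{-\theta}=(w\eta^{n+1})^{1/(n+1)}\leq C$. Thus $g\geq m/C$ at the maximum point. Using (i) once more, we find $e^z\leq C/m$ there, and hence in all of $V$.
\end{proof}

In the next estimate, the minimum point of $u$ may be arbitrarily close to $\p S$. This is needed for tilted sections.

\begin{propo}\label{upper}
Let $S$ be convex, with $B_1\subset S\subset B_n$. Let $u\in C^4(\overline S)$ satisfy $D^2u>0$, $u=0$ on $\p S$, $\min u=-1$ and $\A[u]\leq\Lambda$. Then, with constants depending only on $n$ and $\Lambda$:
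\begin{itemize}
\item[(i)] $(\det D^2u)^\theta\leq C(1+|Du|)/|u|$ in $S$;
\item[(ii)] $|\{u<-1+\tau\}|\geq c\,\tau^{n/2}$ for $0<\tau\leq1/2$.
\end{itemize}
\end{propo}

\begin{proof}
(i) Let $\varrho=\sqrt{1+|p|^2}$ and $\Phi=u^*+1-\varrho/2$, evaluated at $p=Du(x)$. Since $u\leq0$ in $B_1$, we have $u^*\geq|p|$. Therefore
$$\varrho/2\leq\Phi\leq n|p|+2,\qquad\Phi-p\cdot D_p\Phi=|u|+1-\frac1{2\varrho}\leq2 .$$
Put $Z=d^{-\theta}\Phi$ and $H=\tr(D_p^2\varrho\,D^2u)$. Since $\det D^2_p\varrho=\varrho^{-(n+2)}$, the arithmetic-geometric mean inequality gives
$$H\geq n(d^{-\theta}\varrho)^{-(n+2)/n}\geq n(2Z)^{-(n+2)/n}.$$
Let $\alpha=-\theta\log d$, $\phi=\log\Phi$ and $\lambda=\log|u|$. By \eqref{logw} and \eqref{chain},
\begin{gather*}
L\alpha=\frac{\A[u]d^{-\theta}}{n+1}-(n+1)\|\alpha\|^2,\qquad L\lambda=-\frac n{|u|}-\|\lambda\|^2,\\
L\phi=\frac{n-H/2}\Phi-(n+2)\langle\phi,\alpha\rangle-\|\phi\|^2 .
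\end{gather*}
The function $\log(Z/|u|)=\alpha+\phi-\lambda$ attains its minimum in $S$. At that point $D\alpha=D\lambda-D\phi$, and so
$$0\leq\frac{\Lambda d^{-\theta}}{n+1}-n\|\lambda\|^2+n\langle\lambda,\phi\rangle+\frac{n-H/2}\Phi+\frac n{|u|}.$$
We have $\langle\lambda,\phi\rangle=-p\cdot D_p\Phi/(|u|\Phi)$. Multiplying by $\Phi$, we obtain
$$\frac H2\leq\frac{\Lambda Z}{n+1}+n+\frac{2n}{|u|}.$$
So either $Z\geq1$, or $Z^{-(n+2)/n}\leq C/|u|$. In both cases $Z\geq c|u|$ at the minimum point. Hence $Z\geq c|u|$ in $S$, which proves (i).

(ii) The set $S_\tau=\{u<-1+\tau\}$ contains a ball of radius $\tau$, by convexity. By John's lemma, $x_c+TB_1\subset S_\tau\subset x_c+nTB_1$ for some point $x_c$ and some linear map $T$. Then $\|T^{-1}\|\leq n/\tau$. If $x_0$ is the minimum point of $u$, then $x_c+(x_c-x_0)/n\in\overline{S_\tau}$, so $u(x_c)\leq-1+n\tau/(n+1)$. Let
$$Q(x)=\frac{\tau}{2n^2(n+1)}|T^{-1}(x-x_c)|^2 .$$
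Since $Q\leq\tau/(2n+2)$ in $S_\tau$, the function $u-Q$ has a minimum inside $S_\tau$. At that point,
$$|Du|=|DQ|\leq1,\qquad|u|\geq1/2,\qquad\det D^2u\geq\det D^2Q\geq c\,\tau^n|S_\tau|^{-2}.$$
Now (ii) follows from (i).
\end{proof}

\subsection{Consequences for maximizers}
For a convex function $u$ and a point $Y=(y,s)$ with $s<u(y)$, define the \emph{dual section}
$$S_u^*(Y)=\{p:\ p\cdot y-u^*(p)\geq s\}.$$
It consists of the slopes of those supporting planes that pass through or above $Y$. If $u$ is finite near $y$, this set is compact and convex, and it contains $\p u(y)$.

\begin{lemma}\label{limit}
Let $u$ be maximal in $(G,G^*)$, and let $u_k$ be given by Proposition \ref{approx}.
\begin{itemize}
\item[(i)] Let $\ell$ be affine, and suppose that $S=\{u<\ell\}$ is nonempty and $\overline S\subset G$. Then $\det D^2u_k\leq C$ on each compact subset of $S$, for all large $k$. If $h=\max(\ell-u)$ and $0<\tau\leq1/2$, then
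$$|\{u<\ell-(1-\tau)h\}|\geq c\,\tau^{n/2}|S|,$$
where $c$ depends only on $n$ and on upper bounds for $\|f\|_{L^\infty}$ and $h|S|$.
\item[(ii)] Let $Y=(y,s)$ satisfy $s<u(y)$ and $S_u^*(Y)\subset G^*$. Let $\ell\leq u$ be affine, with $\ell(y)<s$, and let $\eta_0>0$. Then there is $c>0$ with the following property. If $D$ is compact, and all supporting planes of $u$ at points of $D$ pass at least $\eta_0$ above $Y$, then
$$\mu_u(D)\geq c\,|D|\Big(\max_D(u-\ell)\Big)^{-\frac{n+2}{n+1}}.$$
\item[(iii)] If $\p u(x_0)\subset G^*$, then $\det D^2u_k\geq c$ in a fixed neighborhood of $x_0$, for all large $k$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For large $k$, the sets $S_k=\{u_k<\ell\}$ lie in a fixed compact subset of $G$, so \eqref{super} holds on them. Let $h_k=\max(\ell-u_k)$, and let $x\mapsto x_k+T_kx$ be a John normalization of $S_k$. The function $h_k^{-1}(u_k-\ell)(x_k+T_kx)$ satisfies the hypotheses of Proposition \ref{upper}, because this change of variables multiplies $\A$ by $(h_k|\det T_k|)^{2\theta}$. The gradients $Du_k$ are locally uniformly bounded, and the volumes of the sublevel sets converge. Both assertions follow.

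(ii) Let $u^\sharp$ and $u_k^*$ be the Legendre transforms of $u$ and $u_k$ taken over $\overline B$. Then $u^\sharp=u^*$ on $\overline B$, and $u_k^*\to u^\sharp$ uniformly. The convex set $\{p\cdot y-u^\sharp(p)\geq s\}$ meets $\overline B$ exactly in $S_u^*(Y)\subset B_{R-2}$, so it equals $S_u^*(Y)$. By concavity, the sets $\{p\cdot y-u_k^*(p)\geq s\}$ lie in a fixed compact subset of $G^*$ for large $k$.

Form $\eta_k$ from $u_k$ as in Theorem \ref{hopf-thm}. We have just shown that $Du_k$ maps $\{\eta_k\geq0\}$ into that compact set. Hence $\{\eta_k\geq0\}$ does not meet $\p B$, and \eqref{sub} holds on it. Note also that $y\in B$ and $D\subset B$, since $\p u(x)=\{x\}$ for $|x|\geq R-1$. We apply Theorem \ref{hopf-thm}(ii) with $\ell-\varepsilon_k$, where $\varepsilon_k=\|u_k-u\|_{L^\infty(B)}+1/k$. By the convergence of subdifferentials, $\eta_k\geq\eta_0/2$ on $D$ for large $k$. Thus
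$$\det D^2u_k\geq c\,(u_k-\ell+\varepsilon_k)^{-\frac{n+2}{n+1}}\quad\text{on }D.$$
We conclude by $\mu_u(D)\geq\limsup\mu_{u_k}(D)$.

(iii) Take $Y=(x_0,u(x_0)-h)$. As $h\to0$, the compact sets $S_u^*(Y)$ decrease to $\p u(x_0)$, so we can fix $h$ with $S_u^*(Y)\subset G^*$. Then $\eta_k\geq h/2$ near $x_0$ for large $k$. Theorem \ref{hopf-thm}(i) applies as in (ii).
\end{proof}

By weak continuity, the bounds for $\det D^2u_k$ in (i) and (iii) give the same bounds for the density of $\mu_u$.

\begin{lemma}\label{regular}
Let $u$ be maximal in $(G,G^*)$. Suppose that $x_0\in G$, that $\p u(x_0)\subset G^*$, and that some supporting plane $\ell$ touches $u$ only at $x_0$. Then, near $x_0$, we have $u\in W^{4,q}$ for all $q<\infty$, $D^2u>0$ and $\A[u]=f$.
\end{lemma}

\begin{proof}
The sections $\{u<\ell+h\}$ shrink to $x_0$ as $h\to0$. By Lemma \ref{limit}(i) and (iii), there is a neighborhood of $x_0$ on which $c\leq\det D^2u_k\leq C$ for large $k$. After shrinking it, we may assume that $Du_k$ maps it into a fixed compact subset of $G^*$. Then \eqref{super} and \eqref{sub} give $\A[u_k]=\tilde f_k$ there. We apply Theorem \ref{int-thm} on $\{u_k<\ell+h\}$, with $h$ small and fixed, and let $k\to\infty$.
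\end{proof}

\section{Proof of the classical solvability}\label{graph-sec}

\subsection{Boundary properties of maximizers}
We state three lemmas, deduce Theorem \ref{graph-thm} from them, and then prove them. The first uses only convexity.

\begin{lemma}\label{picture}
Let $u$ and $\varphi$ be convex near $x_0$, with $\varphi\in C^{2,1}$ and $D^2\varphi(x_0)>0$. Assume that, near $x_0$, we have $u=\varphi$ on a ball whose boundary contains $x_0$. Let $\ell_0$ be the tangent plane of $\varphi$ at $x_0$. Then, in suitable affine coordinates $x=(x',x_n)$ centered at $x_0$,
\begin{equation}\label{sandwich}
\tfrac14|x'|^2\leq u(x)-\ell_0(x)\leq C(|x'|^2+|x_n|)\quad\text{near }0,
\end{equation}
and $\p(u-\ell_0)(0)=\{te_n:0\leq t\leq\beta\}$ for some $\beta\geq0$.
\end{lemma}

The second lemma excludes corners.

\begin{lemma}\label{corner}
Let $u,\varphi,x_0$ be as in Lemma \ref{picture}. Assume that for every $Y=(y,s)$ close to $(x_0,u(x_0))$ with $\varphi(y)<s<u(y)$, there is a function $\tilde u$, equal to $u$ near $x_0$, which is maximal in a pair $(G,G^*)$ with $S_{\tilde u}^*(Y)\subset G^*$. Then $u$ is differentiable at $x_0$.
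\end{lemma}

The third lemma excludes segments that issue from the boundary.

\begin{lemma}\label{segment}
Let $u$ be maximal in $(G,G^*)$, and let $\ell$ be a supporting plane of $u$. Suppose that, near $x_1\in G$, the set $\{u=\ell\}$ is a nontrivial segment with endpoint $x_1$, lying on a line $\mathsf L$. Then there is no $c>0$ such that $u-\ell\geq c\dist(\cdot,\mathsf L)^2$ near $x_1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{graph-thm}]
Changing $\varphi$ outside a large ball, we may assume that it is standard. We extend $f$ by zero. The class $S[\varphi,\Omega]$ is compact under uniform convergence, and $A(v,\p\Omega)$ does not depend on $v$ in this class. So a maximizer exists by Lemma \ref{area-lem}(i). Let $u$ be any maximizer, and put
$$G=\Omega,\qquad G^*=D\varphi(\Omega).$$
The set $G^*$ is open and bounded. By \eqref{data}, a tangent plane of $\varphi$ at a point of $\overline\Omega$ touches $\varphi$ only at that point. For $z\notin\Omega$, we have $\p\varphi(z)\subset\p u(z)$; on $\p\Omega$ this follows from Lemma \ref{picture}. Hence
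\begin{equation}\label{outer}
\R^n\setminus G^*=\p\varphi(\R^n\setminus\Omega),\qquad u^*=\varphi^*\ \text{ outside }G^*.
\end{equation}
By \eqref{pin}, every competitor belongs to $S[\varphi,\Omega]$. Thus $u$ is maximal in $(G,G^*)$.

\smallskip
\emph{Step 1: the boundary condition.} Let $Y=(y,s)$ satisfy $\varphi(y)<s<u(y)$. For $p\notin G^*$, \eqref{outer} gives $p\cdot y-u^*(p)\leq\varphi(y)<s$. So $S_u^*(Y)\subset G^*$. By Lemma \ref{corner} with $\tilde u=u$, the function $u$ is differentiable at each point of $\p\Omega$. Its gradient there is $D\varphi$.

\smallskip
\emph{Step 2: strict convexity at the boundary.} Let $x_0\in\p\Omega$, and let $\ell_0$ be the tangent plane at $x_0$. We contract towards $x_0$ and use convexity. The lower bound in \eqref{sandwich} then gives $u-\ell_0\geq c\dist(\cdot,\mathsf L)^2$ on bounded sets, for some line $\mathsf L$ through $x_0$. So $\{u=\ell_0\}$ is a compact segment on $\mathsf L$. Its points other than $x_0$ lie in $\Omega$, because $\varphi>\ell_0$ away from $x_0$. If the segment were nontrivial, it would have an endpoint in $\Omega$, contrary to Lemma \ref{segment}. Hence $\{u=\ell_0\}=\{x_0\}$.

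\smallskip
\emph{Step 3: interior regularity.} Let $\ell$ be a supporting plane at a point of $\Omega$. By Steps 1 and 2, the compact convex set $F=\{u=\ell\}$ does not meet $\p\Omega$. Therefore $F\subset\Omega$, and \eqref{outer} shows that $D\ell\in G^*$. In particular, $\p u(x)\subset G^*$ for all $x\in\Omega$.

For small $h$, the section $\{u<\ell+h\}$ is compactly contained in $\Omega$. By Lemma \ref{limit}(i) and (iii), we have $c\,dx\leq\mu_u\leq C\,dx$ near an extreme point of $F$. By Theorem \ref{loc-thm}, $F$ is a single point. Now Lemma \ref{regular} applies at every point of $\Omega$. Since $u$ is convex and differentiable near $\overline\Omega$, it is $C^1$ there. If $f$ is smooth, so is $u$, by the Schauder theory.

\smallskip
\emph{Step 4: uniqueness.} Two maximizers have positive definite Hessians in $\Omega$. These Hessians coincide by strict concavity, and so the maximizers coincide.

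Now let $\hat u$ be any solution of \eqref{fbvp} with the stated properties, extended by $\varphi$. Along a line, its derivative increases on each interval contained in $\Omega$, and it agrees with the derivative of $\varphi$ outside $\Omega$. So $\hat u\in S[\varphi,\Omega]$. We show that $\hat u$ is a maximizer.

Let $D\subset\Omega$ be compact. The tangent planes of $u$ at points of $D$ lie strictly below $\hat u$ on $\p\Omega$. The tangent planes of $\hat u$ at points of $\p\Omega$ lie strictly below $u$ on $D$. Hence there is a compact set $D'\subset\Omega$ such that:
\begin{itemize}
\item the tangent planes of $u$ at points of $D$ lie below $\hat u$ outside $D'$;
\item the supporting planes of $\hat u$ at points outside $D'$ lie below $u$ on $D$.
\end{itemize}
Let $u_D$ be the supremum of these two families of planes. Then $u_D$ is convex, $u_D=u$ on $D$, and $u_D=\hat u$ outside $D'$. By \eqref{concave} and two integrations by parts, $\J(u_D)\leq\J(\hat u)$. The functions $u_D$ are uniformly bounded in $\Omega$, and $A(u_D,\Omega)\geq A(u,D)$. Letting $D$ exhaust $\Omega$, we obtain $\J(u)\leq\J(\hat u)$. Thus $\hat u=u$.
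\end{proof}

\subsection{Proofs of the boundary properties}

\begin{proof}[Proof of Lemma \ref{picture}]
Subtract $\ell_0$. Choose coordinates in which $D^2\varphi(0)=I$ and $u=\varphi$ on $\{x_n\leq-\Lambda|x'|^2\}$ near $0$, for some $\Lambda>0$. For small $x$ with $x'\neq0$, let $z=(x',-2\Lambda|x'|^2)$. Then $u=\varphi$ near $z$. Since $\varphi\in C^{2,1}$,
$$\varphi(z)=\tfrac12|x'|^2+O(|x'|^3),\qquad\varphi_n(z)=O(|x'|^2).$$
Therefore
$$u(x)\geq\varphi(z)+\varphi_n(z)(x_n-z_n)\geq\tfrac12|x'|^2-C|x'|^2|x| .$$
Also $u(x)\leq\varphi(z)+C|x_n-z_n|$, because $u$ is Lipschitz. This proves \eqref{sandwich}. It follows that $0\in\p u(0)$ and that every $p\in\p u(0)$ has $p'=0$. Finally, $p_n\geq0$ because $u(-te_n)=O(t^2)$ for $t>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{corner}]
We subtract $\ell_0$ and use the coordinates of Lemma \ref{picture}. This changes only the constant in Lemma \ref{limit}(ii). Suppose that $\beta>0$, so that $u\geq\beta x_n$. Fix a small $t>0$, and let $Y=(te_n,\beta t/2)$. Then $\varphi(te_n)<\beta t/2<u(te_n)$. Let $\tilde u$ be given by the hypothesis. It agrees with $u$ near $0$, so $\tilde u\geq\max(0,\beta x_n)$ everywhere.

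For a large constant $N$ and small $r$, put
$$D_r=\{|x'|\leq r,\ Nr^2\leq x_n\leq2Nr^2\}.$$
Let $x\in D_r$ and $p\in\p u(x)$. By convexity and \eqref{sandwich},
$$p_n\geq\frac{u(x)-u(x',0)}{x_n}\geq\beta-\frac CN\geq\frac34\beta,$$
once $N$ is fixed large enough. The height of the corresponding supporting plane above $Y$ is
$$u(x)+p\cdot(te_n-x)-\frac{\beta t}2\geq\frac{\beta t}4-Cr\geq\frac{\beta t}8,$$
if $r$ is small. We apply Lemma \ref{limit}(ii) to $\tilde u$, with $\ell=0$ and $\eta_0=\beta t/8$. Since $u\leq Cr^2$ on $D_r$, we get
$$\mu_u(D_r)\geq c\,r^{n+1}\,r^{-2\frac{n+2}{n+1}}=c\,r^{\,n-1-\frac2{n+1}},$$
with $c$ independent of $r$.

On the other hand, $0\leq u\leq Cr^2$ on $\{|x'|\leq2r,\ 0\leq x_n\leq2Nr^2\}$. So every $p\in\p u(D_r)$ satisfies $|p'|\leq Cr$, and $|p_n|\leq C$ because $u$ is Lipschitz. Hence $\mu_u(D_r)\leq Cr^{n-1}$. The two bounds are incompatible as $r\to0$. Thus $\beta=0$.
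\end{proof}

\begin{proof}[Proof of Lemma \ref{segment}]
We may take $\ell=0$ and $x_1=0$. After a rotation, there is $r>0$ such that $\overline{B_r}\subset G$ and
$$\{u=0\}\cap\overline{B_r}=\{te_n:0\leq t\leq r\}.$$
Suppose that $u\geq c|x'|^2$ in $B_r$. Then the convex sets $C_s=\{u<s\}\cap B_r$ satisfy
\begin{equation}\label{thin}
|C_s|\leq Cs^{(n-1)/2}.
\end{equation}
Consider the tilted sections
$$S_s=\{u<\ell_s\},\qquad\ell_s(x)=s(1-2x_n/r).$$
As $s\to0$, the sets $S_s\cap\overline{B_r}$ lie in arbitrarily small neighborhoods of $\{te_n:0\leq t\leq r/2\}$. So, for small $s$, we have $S_s\subset\subset B_r$ and $h:=\max(\ell_s-u)\in[s,3s]$. By convexity, $S_s\supset\frac14C_s$.

Fix $\tau\in(0,1/2)$. Since $h\geq s$,
$$\{u<\ell_s-(1-\tau)h\}\subset\{u<s(\tau-2x_n/r)\}.$$
On the right hand set, $x_n<\tau r/2$. If $s\leq s_0(\tau)$, then also $x_n>-\tau r/2$ there, and hence $u<2\tau s$. So this set lies in $C_{2\tau s}\cap\{|x_n|<\tau r/2\}$.

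Each slice $C_{2\tau s}\cap\{x_n=t\}$ with $|t|<r/2$ is the base of a cone with vertex $re_n$, contained in $\overline{C_{2\tau s}}$. Its $(n-1)$-dimensional measure is therefore at most $2n|C_{2\tau s}|/r$. Lemma \ref{limit}(i) now gives
$$2n\tau\,|C_{2\tau s}|\geq c\,\tau^{n/2}|S_s|\geq c\,4^{-n}\tau^{n/2}|C_s|\qquad\text{for }s\leq s_0(\tau),$$
where $c$ is independent of $\tau$ and $s$. Choose $\tau$ so small that this implies
$$|C_{2\tau s}|\geq(2\tau)^{\frac{n-2}2+\frac14}|C_s| .$$
Iterating along $s_j=(2\tau)^js_0$, we get $|C_{s_j}|\geq c\,s_j^{(2n-3)/4}$. This contradicts \eqref{thin} for large $j$.
\end{proof}

\section{The affine Plateau problem}\label{plateau-sec}

In this section $f=0$. Let $K_{\rm out}$ be the intersection of the supporting half-spaces of $K_0$ at the points of $\N$. The set $\N$ is the closure of its relative interior. So these half-spaces also support every convex body $K$ with $\N\subset\p K$, and
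$$\operatorname{conv}\N\subset K\subset K_{\rm out}.$$
The hemisphere condition says that no nonzero vector has nonpositive inner product with all outer normals of $\N$. Hence $K_{\rm out}$ is bounded. Also, $\operatorname{conv}\N$ has nonempty interior. By Blaschke's selection theorem and Lemma \ref{area-lem}(i), a maximizer exists. We fix one, call it $K$, and put $\M=\p K\setminus\N$.

A \emph{chart} at $X\in\p K$ is a system of affine coordinates in which the upward vertical ray from $X$ meets the interior of $K$. The lower boundary of $K$ is then the graph of a convex function $u$. We have $X=(x,u(x))$, with $x$ in the interior of the projection of $K$. We set $u=+\infty$ outside this projection. A change of affine coordinates multiplies affine area by a constant.

\subsection{Localization}
The next lemma reduces the problem to the setting of Section \ref{approx-sec}.

\begin{lemma}\label{localize}
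Fix a chart at $X=(x,u(x))\in\p K$.
\begin{itemize}
\item[(i)] If $X\in\M$, there is a function $\tilde u$, equal to $u$ near $x$, which is maximal in a pair $(G,G^*)$ with $x\in G$. If every supporting plane of $K$ at $X$ touches $K$ only at $X$, then also $\p\tilde u(x)\subset G^*$.
\item[(ii)] Let $Y=(y,s)$ be an interior point of $K_{\rm out}$, with $y$ in the interior of the projection of $K$ and $s<u(y)$. Then there is a function $\tilde u$, equal to $u$ near $x$, which is maximal in a pair $(G,G^*)$ with $S_{\tilde u}^*(Y)\subset G^*$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Choose $r$ so that $\overline{B_{2r}(x)}$ lies in the interior of the projection and the graph of $u$ over it lies in $\M$. Let $\tilde u$ be a standard function equal to $u$ on this ball. Put
$$G=B_r(x),\qquad G^*=\R^n\setminus\p\tilde u(\R^n\setminus G).$$
Then $G^*$ is open and bounded. By \eqref{pin}, every competitor $v$ equals $\tilde u$ outside $G$. Replace $u$ by $v$ over $G$. The new function is convex, and it stays strictly below the concave upper boundary of $K$ over $\overline G$. So we obtain a convex body whose boundary still contains $\N$. The maximality of $K$ shows that $\tilde u$ is maximal in $(G,G^*)$. The last assertion follows from the definition of $G^*$.

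(ii) Let $h(p)=u^*(p)=h_K(p,-1)$; this function is Lipschitz. Let $E$ be the closed set of those $p$ for which $(p,-1)$ is an outer normal of $K_0$ at a point of $\N$. Since $Y$ is interior to $K_{\rm out}$, the compact set $S_u^*(Y)$ is disjoint from $E$. Let $G^*$ be a bounded open neighborhood of $S_u^*(Y)$ whose closure is disjoint from $E$.

Let $B^*$ be an open ball containing $\overline{G^*}$ and all subgradients of $u$ at points near $x$. Take $C$ so large that
$$\tilde h=\max(h,|p|^2/2-C)$$
equals $h$ on $B^*$, and put $\tilde u=\tilde h^*$. Then $\tilde u$ is standard, $\tilde u=u$ near $x$, and $S_{\tilde u}^*(Y)=S_u^*(Y)$. Define the bounded open set
$$G=\R^n\setminus\p\tilde h(\R^n\setminus G^*).$$
By \eqref{pin}, every competitor $v$ satisfies $v^*=\tilde h$ outside $G^*$.

On the cone generated by $G^*\times\{-1\}$, replace $h_K$ by the one-homogeneous extension of $v^*$. The result is one-homogeneous and locally convex in $\R^{n+1}\setminus\{0\}$. Hence it is the support function of a compact convex set $K'$. It agrees with $h_K$ near each outer normal of $\N$, so $K'$ and $K$ have the same faces in those directions. Thus $\N\subset\p K'$. By Lemma \ref{area-lem}(ii) and (iii), for large $R$,
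$$A(v,B_R)-A(\tilde u,B_R)=\int_{G^*}\big\{(\det\p^2v^*)^{1-\theta}-(\det\p^2h)^{1-\theta}\big\}dp=A(K')-A(K)\leq0 .$$
So $\tilde u$ is maximal in $(G,G^*)$.
\end{proof}

\subsection{Proof of Theorem \ref{plateau-thm}}
By a \emph{face} we mean the intersection of $K$ with a supporting plane.

\smallskip
\emph{Step 1: tangent planes along $\Gamma$.} Let $X_0\in\Gamma$. Choose the vertical direction to point from $X_0$ into the interior of $\operatorname{conv}\N$. This gives a chart at $X_0$ for both $K$ and $K_0$. Their lower boundary functions $u$ and $\varphi$ satisfy the hypotheses of Lemma \ref{picture}. Points $(y,s)$ near $X_0$ with $s>\varphi(y)$ are interior to $K_0$, and hence to $K_{\rm out}$. By Lemmas \ref{localize}(ii) and \ref{corner}, $K$ has only one supporting plane at $X_0$. It is the tangent plane of $K_0$.

\smallskip
\emph{Step 2: faces that meet $\N$ are points.} This is clear for faces through a point in the relative interior of $\N$. Let $X_0\in\Gamma$, and let $\mathsf H\geq0$ be the height above the tangent plane at $X_0$. By \eqref{sandwich}, there is a line $\mathsf L$ through $X_0$ in this plane such that
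$$\dist(X,\mathsf L)^2\leq C\,\mathsf H(X)$$
for all $X\in K$ near $X_0$. Contracting towards $X_0$, we see that this holds for all $X\in K$, with a larger constant. So the face through $X_0$ is a segment on $\mathsf L$. Since $K_0$ is strictly convex, the points of this segment other than $X_0$ belong to $\M$. If it were nontrivial, it would have an endpoint $X_1\in\M$. In a chart at $X_1$, Lemmas \ref{localize}(i) and \ref{segment} give a contradiction.

It follows that no point of $\M$ lies on a tangent plane of $K_0$ at a point of $\N$. Since $\N$ is compact, $\M$ is contained in the interior of $K_{\rm out}$.

\smallskip
\emph{Step 3: all faces are points.} Suppose that a face $F$ has more than one point. By Step 2, $F\subset\M$. Let $X_1=(x_1,u(x_1))$ be an exposed point of $F$, written in a chart at $X_1$, and let $\ell$ be the affine function whose graph contains $F$.

For small $h>0$, the point $Y=(x_1,u(x_1)-h)$ is interior to $K_{\rm out}$. Its dual section contains $\p u(x_1)$. By Lemmas \ref{localize}(ii) and \ref{limit}(iii), we have $\mu_u\geq c\,dx$ near $x_1$.

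Next, take $\tilde u$ and $G$ from Lemma \ref{localize}(i). Let $t$ be an affine function that vanishes at $x_1$ and is positive on the rest of the projection of $F$. If we choose first $\delta$ and then $\varepsilon$ small, the section $\{\tilde u<\ell+\varepsilon(\delta-t)\}$ contains $x_1$ and is compactly contained in $G$. By Lemma \ref{limit}(i), we have $\mu_u\leq C\,dx$ near $x_1$. Since $x_1$ is an extreme point of the contact set $\{u=\ell\}$, this contradicts Theorem \ref{loc-thm}.

\smallskip
\emph{Step 4: regularity.} By Step 3, Lemmas \ref{localize}(i) and \ref{regular} apply at every point of $\M$. Together with the Schauder theory, they show that $\M$ is smooth and affine maximal, with positive curvature. With Step 1, this shows that $K$ has a unique supporting plane at every boundary point. Therefore $\p K$ is $C^1$. \qed

\end{document}
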